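\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,a4wide}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Mc}{\mathcal{M}}
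\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Xs}{\mathscr{X}}

\setlist{nosep}
\numberwithin{equation}{section}

\title[Cubic units and cuspidal cohomology]{Cubic units and the cuspidal cohomology of subgroups of $\SL_3(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove a conjecture of Ash and Yasaki, which states that modular symbols built from units of totally real cubic fields span the cuspidal cohomology of every finite index subgroup of $\SL_3(\Z)$. We show that one suitably chosen field already suffices, that there are $\gg X^{1/3}(\log X)^{-2}$ such fields of discriminant at most $X$, and that the same holds in every weight. It follows that every cohomological cusp form on $\GL_3$ over $\Q$ has non-zero toric periods along infinitely many cubic fields. We also give a variant for torsion classes and end with some open questions.
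\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Motivation and previous work}

A hyperbolic element of $\SL_2(\Z)$ is a unit in a real quadratic field. It determines a closed geodesic and a binary quadratic form $Q$, and hence a cycle integral $\int f(z)Q(z,1)^{k-1}\,\mathrm{d}z$ for every cusp form $f$ of weight $2k$. Katok \cite{Katok} proved that these integrals determine $f$. Manin's continued fraction method \cite{Manin} writes each of them as a finite sum of periods of $f$, and Kohnen and Zagier \cite{KZ} made these sums explicit. By Waldspurger's formula \cite{Waldspurger}, their averages over a class group are governed by central $L$-values.

For $\SL_3(\Z)$, the closed geodesics are replaced by flat two-dimensional tori attached to totally real cubic fields. Their dimension is the lowest degree in which cuspidal cohomology occurs, so cohomological cusp forms can be integrated over them. Much less is known about these integrals. No analogue of Waldspurger's formula is available, and a two-dimensional homology class has no general reason to be a combination of tori. Avramidi and Nguyen-Phan \cite{ANP} showed that closed flats give non-zero homology classes in suitable finite covers. Their result does not say which cusp forms these classes detect.

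Ash and Yasaki studied such questions by means of modular symbols, first for real quadratic fields and $\GL_2$ \cite{AY1}, and then for cubic fields and $\GL_3$ \cite{AY2}. Their computations in the cubic case led to the conjecture that we prove here.

\subsection{The conjecture: discussion and example}

Let $\Gamma\subset\SL_3(\Z)$ have finite index. By \cite{BLS}, it contains a principal congruence subgroup $\Gamma(N)$. Let $V_m$ be the irreducible rational representation of $\GL_3$ of highest weight $(m,0,-m)$, so that $V_0=\Q$. These are the only irreducible coefficient modules for which $\Gamma$ can have cuspidal cohomology \cite[Chapter II]{BW}. Let $\St$ be the Steinberg module of $\GL_3(\Q)$, which is generated by symbols $[x_1,x_2,x_3]$ with $x_i\in\Q^3\setminus\{0\}$. Borel--Serre duality gives
\[
H_0(\Gamma,\St\otimes V_m)\cong H^3(\Gamma,V_m)\supset H^3_{\cusp}(\Gamma,V_m).
\]

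Let $E$ be a totally real cubic field and $\iota\colon E\to M_3(\Q)$ an embedding. The group $U_\iota\coloneqq\Gamma\cap\iota(E)$ is free abelian of rank two. Let $\alpha,\beta$ be a basis of $U_\iota$, and let $v\in V_m$ be fixed by $\iota(E^\times)$. We call the class of
\begin{equation}\label{eq:toral}
\bigl([x,\alpha x,\alpha\beta x]-[x,\beta x,\alpha\beta x]\bigr)\otimes v
\end{equation}
in $H_0(\Gamma,\St\otimes V_m)$ a \emph{toral class}. It does not depend on $x$, and it is cuspidal. Let $C_m(\Gamma,E)$ be the span of the toral classes for all $\iota$ and $v$.

\begin{conj}[Ash--Yasaki \cite{AY2}]
We have
\[
\sum_E C_0(\Gamma,E)=H^3_{\cusp}(\Gamma,\Q),
\]
where $E$ runs through the totally real cubic fields.
\end{conj}

Ash and Yasaki also asked whether each summand on its own is always the whole space.

For most fields the units are huge, and there is little control over \eqref{eq:toral}. We therefore work with the fields
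\[
E_{a,b}\coloneqq\Q(\theta),\qquad f_{a,b}(\theta)=0,\qquad f_{a,b}(T)\coloneqq T(T-a)(T-b)-1,
\]
where $2\leq a<b$ are integers. Polynomials of this shape were used by Ankeny, Brauer, and Chowla \cite{ABC} to construct fields with small regulator. The numbers $\theta$ and $\theta-a$ are units, and for this pair the two symbols in \eqref{eq:toral} are
\[
[1,\theta,\theta(\theta-a)]\qquad\text{and}\qquad[1,\theta-a,\theta(\theta-a)].
\]
Both triples are bases of $\Z[\theta]$, however large $a$ and $b$ are. Pairs of cones of this kind also appear in the work of Thomas and Vasquez \cite{TV} on Shintani domains.

\subsection{Main results}

Our main theorem proves the conjecture in every weight, and with a single field.

\begin{thm}\label{thm:main}
Let $\Gamma(N)\subset\Gamma\subset\SL_3(\Z)$, let $m\geq0$, and let $q\geq5$ be a prime not dividing $N$. Then there is a positive integer $M$, prime to $q$, with the following property. Let $2\leq a<b$ be multiples of $M$ such that $q\nmid ab(a-b)$ and such that $f_{a,b}$ has a root modulo $q$. Then
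\[
C_m(\Gamma,E_{a,b})=H^3_{\cusp}(\Gamma,V_m).
\]
In particular, the conjecture of Ash and Yasaki is true.
\end{thm}

\begin{rmks}
\
\begin{enumerate}[leftmargin=*]
\item Such pairs $(a,b)$ exist. The conditions at $q$ hold whenever $a\equiv-1$ and $2b\equiv1\pmod q$, in which case $1$ is a root.
\item The theorem gives an analogue of Katok's result: a harmonic cuspidal $2$-form for $\Gamma$ is determined by its integrals over the closed flats attached to $E_{a,b}$.
\item The field depends on $\Gamma$ and $m$. We do not decide whether every totally real cubic field works, so the further question of Ash and Yasaki is answered only in part.
\end{enumerate}
\end{rmks}

Counting the fields in Theorem \ref{thm:main} gives the following.

\begin{cor}\label{cor:count}
Fix $\Gamma$ and $m$. For large $X$, there are $\gg X^{1/3}(\log X)^{-2}$ totally real cubic fields $E$ of discriminant at most $X$ with $C_m(\Gamma,E)=H^3_{\cusp}(\Gamma,V_m)$.
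\end{cor}

In the language of automorphic representations, this is a non-vanishing result for toric periods.

\begin{cor}\label{cor:periods}
Let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_3(\A_\Q)$ whose central character has finite order. For large $X$, there are $\gg X^{1/3}(\log X)^{-2}$ totally real cubic fields $E$ of discriminant at most $X$ such that
\[
\int_{\R_{>0}E^\times\backslash\A_E^\times}\varphi(\iota(t))\chi(t)\,\mathrm{d}t\neq0
\]
for some embedding $\iota$, some smooth vector $\varphi\in\pi$, and some Hecke character $\chi$ of $E$ of finite order.
\end{cor}

The proof also applies to torsion classes. A $\Gamma$-invariant homomorphism $\Phi$ from $\St$ to a field $k$ defines a class $[\Phi]\in H^2(\Gamma,k)$, see \eqref{eq:cocycle}. Let $T_q$ and $T_q^*$ be the Hecke operators attached to $\operatorname{diag}(q,1,1)$ and its inverse. Both have degree $q^2+q+1$.

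\begin{thm}\label{thm:torsion}
Let $\Gamma=\Gamma(N)$, let $q\geq5$ be a prime not dividing $N$, and let $k$ be a field in which $\#\SL_3(\F_q)$ is invertible. Let $\Phi\colon\St\to k$ be $\Gamma$-invariant, and suppose that $\Phi$ vanishes on all the elements \eqref{eq:toral} with $m=0$ and $v=1$. Then
\[
T_q^*T_q[\Phi]=(q^2+q+1)^2[\Phi].
\]
\end{thm}

The proofs have three steps. First, we take $a$ and $b$ highly divisible away from $q$. Away from $q$, both units are then congruent to a permutation matrix of order three which preserves the standard symbol. As a result, the toral class is a sum of six terms that differ only at $q$. Second, we show that a modular symbol which vanishes on all bases in one congruence class modulo $q$ has trivial cohomology class. Third, a cusp form orthogonal to the toral classes therefore satisfies a linear relation among six of its translates of level $q$. We rule this out by an argument of the type used in Ihara's lemma \cite{Ihara}.

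Section \ref{sec:prelim} collects the background on modular symbols and cuspidal cohomology. Sections \ref{sec:family} and \ref{sec:vanishing} carry out the first two steps. Theorems \ref{thm:main} and \ref{thm:torsion} are proved in Section \ref{sec:proofs}, and the corollaries in Section \ref{sec:cors}. Section \ref{sec:questions} lists some open questions.

\section*{Notation}

\begin{itemize}[leftmargin=*]
\item Vectors are columns, $e_1,e_2,e_3$ is the standard basis, and $e_{ij}$ are the matrix units.
\item $s\coloneqq[e_1,e_2,e_3]\in\St$ is the standard symbol.
\item $R$ is the permutation matrix with $Re_1=e_2$, $Re_2=e_3$, and $Re_3=e_1$. Note that $Rs=s$.
\item $\Xs\coloneqq\SL_3(\R)/\SO_3$, on which $\GL_3(\R)$ acts through $\mathrm{PGL}_3(\R)\cong\SL_3(\R)$.
\item $q\geq5$ is a prime not dividing $N$, and $d\coloneqq\operatorname{diag}(q,1,1)$.
\item $\PP$ is the set of lines in $\F_q^3$.
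\item $\Gc$ is the set of $g\in M_3(\Z)$ with $g\equiv1\pmod q$. Each such $g$ lies in $\GL_3(\Q)$, and $M_g\coloneqq N\lvert\det g\rvert$ is prime to $q$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Coefficient modules}

We realize $V_m$ as the space of rational polynomials $v(z,\zeta)$ of bidegree $(m,m)$ in a column vector $z$ and a row vector $\zeta$, modulo multiples of $\zeta z$. The action is $(gv)(z,\zeta)=v(g^{-1}z,\zeta g)$. This representation is absolutely irreducible, and scalar matrices act trivially. For $Y\in M_3(\Q)$, we put
\[
v_Y\coloneqq(\zeta Yz)^m\in V_m.
\]
This plays the role of $Q(z,1)^{k-1}$. We have $gv_Y=v_{gYg^{-1}}$, so the centralizer of $Y$ fixes $v_Y$. Evaluating at $z=e_1$ and $\zeta=e_2^{\,t}$ shows that $v_R\neq0$.

To prove both theorems at once, we let $(V,k)$ denote one of the following pairs:
\begin{enumerate}[label={\rm(\alph*)}]
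\item $V=V_m$ and $k=\C$;
\item $V=\Z$ with the trivial action, and $k$ as in Theorem \ref{thm:torsion}.
\end{enumerate}
In case (b), we set $m=0$ and $v_Y=1$. In both cases, we write $W\coloneqq\Hom(V,k)$.

\subsection{Modular symbols}

The module $\St$ is the first homology group of the Tits building of $\Q^3$. The symbol $[x_1,x_2,x_3]$ is the class of the apartment spanned by the $x_i$, and is zero if they are linearly dependent. It is alternating, and by \cite{AR} it satisfies
\begin{equation}\label{eq:fourterm}
[x_1,x_2,x_3]-[x_0,x_2,x_3]+[x_0,x_1,x_3]-[x_0,x_1,x_2]=0.
\end{equation}

Put $\Mc(\Gamma)\coloneqq H_0(\Gamma,\St\otimes V)$. A \emph{modular symbol for $\Gamma$} is a homomorphism $\Phi\colon\Mc(\Gamma)\to k$. We also view it as an invariant function on $\St\otimes V$, or as an equivariant map $\St\to W$. Fix $x\in\Q^3\setminus\{0\}$. By \eqref{eq:fourterm}, the rule
\[
(\gamma_0,\gamma_1,\gamma_2)\otimes v\longmapsto[\gamma_0x,\gamma_1x,\gamma_2x]\otimes v
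\]
on the homogeneous bar complex induces a map $\mu\colon H_2(\Gamma,V)\to\Mc(\Gamma)$. Dually, $\Phi$ defines the class $[\Phi]\in H^2(\Gamma,W)$ of the cocycle
\begin{equation}\label{eq:cocycle}
(\gamma_0,\gamma_1,\gamma_2)\longmapsto\Phi[\gamma_0x,\gamma_1x,\gamma_2x].
\end{equation}

We need a second description of this class. For a $\Gamma$-module $L$, let $\Cc^p(L)$ be the module of all functions $(\Q^3\setminus\{0\})^{p+1}\to L$, with the usual simplicial coboundary $\delta$. This is a resolution of $L$, so we have an exact sequence
\begin{equation}\label{eq:resolution}
0\to L\to\Cc^0(L)\to\Cc^1(L)\to\delta\Cc^1(L)\to0.
\end{equation}
By \eqref{eq:fourterm}, an equivariant map $\Phi\colon\St\to L$ is an invariant element of $\delta\Cc^1(L)$. Pullback along $\gamma\mapsto\gamma x$ maps $\Cc^\bullet(L)$ to the standard resolution. Hence, up to a universal sign, $[\Phi]$ is the image of $\Phi$ under the connecting map
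\[
H^0(\Gamma,\delta\Cc^1(L))\to H^2(\Gamma,L)
\]
of \eqref{eq:resolution}. In particular, $[\Phi]$ does not depend on $x$. The same argument in homology applies to $\mu$. It follows that
\begin{equation}\label{eq:natural}
[\Phi\circ h]=h^*[\Phi]\in H^2(\Gamma',W)\qquad\text{if }h\in\GL_3(\Q)\text{ and }h\Gamma'h^{-1}\subset\Gamma.
\end{equation}
Here $h$ acts on $\St\otimes V$ diagonally.

\subsection{Cuspidal cohomology}

The following proposition contains everything that we use from the theory of automorphic forms in the proof of Theorem \ref{thm:main}.

\begin{prop}\label{prop:cusp}
Let $(V,k)=(V_m,\C)$.
\begin{enumerate}[leftmargin=*,label={\rm(\roman*)}]
\item Under the isomorphism $\Mc(\Gamma)\cong H^3(\Gamma,V)$, the image of $\mu$ is $H^3_{\cusp}(\Gamma,V)$. Thus a modular symbol $\Phi$ vanishes on $H^3_{\cusp}(\Gamma,V)$ if and only if $[\Phi]=0$.
\item Each class $[\Phi]$ is represented by a unique $\Gamma$-invariant, $W$-valued, harmonic cuspidal $2$-form $\eta_\Phi$ on $\Xs$. Every such form arises in this way.
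\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline{Y}$ be the Borel--Serre compactification of the five-dimensional orbifold $\Gamma\backslash\Xs$. By \cite{BS}, the boundary of the partial compactification of $\Xs$ is homotopy equivalent to the Tits building. Hence
\[
\Mc(\Gamma)=H_2(\overline{Y},\partial\overline{Y};V)\cong H^3(\Gamma,V).
\]
The natural map $H_2(\overline{Y};V)\to H_2(\overline{Y},\partial\overline{Y};V)$ is the connecting map of the augmented chain complex of the building. To compute it, send $(\gamma_0)$ to the vertex $\Q\gamma_0x$. Send $(\gamma_0,\gamma_1)$ to the path from $\Q\gamma_0x$ to $\Q\gamma_1x$ through the plane that they span, or to zero if the two lines agree. The boundary of $(\gamma_0,\gamma_1,\gamma_2)$ then goes to $[\gamma_0x,\gamma_1x,\gamma_2x]$, so the natural map is $\pm\mu$. Therefore the image of $\mu$ is the interior cohomology in degree $3$, and the classes $[\Phi]$ make up the interior cohomology in degree $2$.

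Harmonic cusp forms inject into the interior cohomology \cite{Borel}, and every interior class comes from the discrete spectrum \cite[Chapter 3]{HR}. The residual spectrum of $\GL_3$ consists of characters \cite{MW}. These contribute only if $m=0$, and then only in degrees $0$ and $5$, because $\mathrm{SU}_3/\SO_3$ is a rational homology sphere. So interior and cuspidal cohomology agree in degrees $2$ and $3$.
\end{proof}

By uniqueness, $\eta_\Phi$ does not change if we shrink $\Gamma$, and $\eta_{\Phi\circ h}=h^*\eta_\Phi$.

\subsection{Toral classes}

The chain $(1,\alpha,\alpha\beta)-(1,\beta,\alpha\beta)$ represents a generator of $H_2$ of the free abelian group on $\alpha$ and $\beta$. So \eqref{eq:toral} is the image under $\mu$ of the fundamental class of $U_\iota$ with coefficient $v$. This explains why it is cuspidal and independent of $x$. Geometrically, $U_\iota$ acts by translations on a flat in $\Xs$. In case (a), the value of $\Phi$ on \eqref{eq:toral} is, up to sign, the integral of $\eta_\Phi(v)$ over the quotient torus.

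\begin{lemma}\label{lem:transfer}
Let $\alpha,\beta\in\iota(E^\times)$ be such that $\alpha^3$ and $\alpha^{-1}\beta$ lie in $\Gamma$, and let $v\in V$ be fixed by $\iota(E^\times)$. Then the class of
\[
\sum_{j=0}^2\alpha^j\Bigl(\bigl([x,\alpha x,\alpha\beta x]-[x,\beta x,\alpha\beta x]\bigr)\otimes v\Bigr)
\]
in $\Mc(\Gamma)$ is an integer multiple of the toral class attached to $\iota$ and $v$.
\end{lemma}

\begin{proof}
In the free abelian group on $\alpha$ and $\beta$, the subgroup $\Lambda$ generated by $\alpha^3$ and $\alpha^{-1}\beta$ has coset representatives $1,\alpha,\alpha^2$. The sum of the three corresponding translates of $(1,\alpha,\alpha\beta)-(1,\beta,\alpha\beta)$ is the lift of the fundamental cycle of a torus to a triple cover. It therefore generates $H_2(\Lambda,\Z)$. By assumption, the map $\Lambda\to\iota(E^\times)$ has image in $U_\iota$. The claim follows since $H_2(U_\iota,\Z)$ is generated by the fundamental class.
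\end{proof}

\section{A polynomial family of toral classes}\label{sec:family}

Throughout this section, $\Gamma=\Gamma(N)$.

\subsection{Degeneracy maps at \texorpdfstring{$q$}{q}}

The group $\Gamma$ maps onto $\SL_3(\F_q)$ with kernel $\Gamma(Nq)$, and so it acts doubly transitively on $\PP$. The stabilizer of the line $\F_qe_1$ is
\[
\Gamma_0\coloneqq\Gamma\cap d^{-1}\Gamma d.
\]
For $\ell\in\PP$, choose $\gamma_\ell\in\Gamma$ with $\gamma_\ell\ell=\F_qe_1$, and put $d_\ell\coloneqq d\gamma_\ell$. The coset $\Gamma d_\ell$ does not depend on this choice, and $\Gamma d_{\gamma\ell}\gamma=\Gamma d_\ell$ for $\gamma\in\Gamma$. In particular, $d_\ell$ conjugates the stabilizer of $\ell$ in $\Gamma$ into $\Gamma$.

For $g\in\Gc$ and $y\in\St\otimes V$, we define
\[
\langle y\rangle_{g,\ell}\coloneqq\text{the class of }d_\ell gy\text{ in }\Mc(\Gamma).
\]
If $\gamma\in\Gamma(M_g)$, then $g\gamma g^{-1}$ lies in $\Gamma$ and is congruent to $\gamma$ modulo $q$. Hence
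\begin{equation}\label{eq:move}
\langle\gamma y\rangle_{g,\ell}=\langle y\rangle_{g,\gamma^{-1}\ell}\qquad\text{for all }\gamma\in\Gamma(M_g).
\end{equation}

\subsection{The units}

Let $2\leq a<b$. Then $f_{a,b}$ is negative at $0$, $a$, and $b$, and positive at $1$ and $b+1$. So it has one root in each of the intervals $(0,1)$, $(1,a)$, and $(b,b+1)$. Its only possible rational roots are $\pm1$, so it is irreducible. Thus $E_{a,b}$ is a totally real cubic field.

In the basis $1,\theta,\theta(\theta-a)$, multiplication by $\theta$ and by $\theta-a$ is given by
\[
A\coloneqq\begin{pmatrix}0&0&1\\1&a&0\\0&1&b\end{pmatrix},\qquad
B\coloneqq\begin{pmatrix}-a&0&1\\1&0&0\\0&1&b-a\end{pmatrix}.
\]
Both lie in $\SL_3(\Z)$, and both specialize to $R$ at $a=b=0$. With $S\coloneqq1+ae_{12}$, we have
\begin{equation}\label{eq:twocones}
[e_1,Ae_1,ABe_1]-[e_1,Be_1,ABe_1]=[e_1,e_2,e_3]-[e_1,e_2-ae_1,e_3]=s-S^{-1}s.
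\end{equation}

We call $u=(u_1,u_2,u_3)\in\F_q^3$ \emph{admissible} if its entries are distinct and have product $1$. An example is $(1,2,2^{-1})$. We say that $(a,b)$ \emph{belongs to} $u$ if
\[
a\equiv u_1-u_2,\qquad b\equiv u_1-u_3\pmod q.
\]
If $q\nmid ab(a-b)$ and $\lambda$ is a root of $f_{a,b}$ modulo $q$, then $(a,b)$ belongs to the admissible triple $(\lambda,\lambda-a,\lambda-b)$.

Let $\ell(u)\in\PP$ be spanned by $c=(u_2,1,u_1u_2)^t$. We have $u=(c_3/c_1,\,c_1/c_2,\,c_2/c_3)$. So the six permutations $\sigma u$ of an admissible triple give six distinct lines, and
\begin{equation}\label{eq:rotate}
R\,\ell(u_1,u_2,u_3)=\ell(u_3,u_1,u_2).
\end{equation}
If $(a,b)$ belongs to $u$, then $Ac=u_1c$, $Bc=u_2c$, and $Sc=(u_1,1,u_1u_2)^t$. Writing $u'\coloneqq(u_2,u_1,u_3)$, we obtain
\begin{equation}\label{eq:eigen}
A\,\ell(u)=B\,\ell(u)=\ell(u),\qquad S\,\ell(u)=\ell(u').
\end{equation}

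\subsection{The six-term formula}

For $g\in\Gc$, an admissible triple $u$, and arbitrary integers $a$ and $b$, we define
\begin{equation}\label{eq:Zdef}
Z_{g,u}(a,b)\coloneqq\sum_{j=0}^2\Bigl(\bigl\langle s\otimes R^jv_A\bigr\rangle_{g,R^j\ell(u)}-\bigl\langle s\otimes R^jSv_A\bigr\rangle_{g,R^j\ell(u')}\Bigr)\in\Mc(\Gamma).
\end{equation}
Here $a$ and $b$ enter only through the vectors $v_A$ and $Sv_A$. Hence $Z_{g,u}$ is a polynomial in $(a,b)$, and it is constant if $m=0$. At $a=b=0$, we have $S=1$ and $v_A=v_R=Rv_R$. So \eqref{eq:rotate} gives
\begin{equation}\label{eq:Zzero}
Z_{g,u}(0,0)=\sum_{\sigma\in\mathfrak{S}_3}\operatorname{sgn}(\sigma)\,\langle s\otimes v_R\rangle_{g,\ell(\sigma u)}.
\end{equation}

\begin{prop}\label{prop:sixterm}
Let $2\leq a<b$ be multiples of $M_g$, and suppose that $(a,b)$ belongs to $u$. Then $Z_{g,u}(a,b)$ is an integer multiple of a toral class attached to $E_{a,b}$.
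\end{prop}

\begin{proof}
Write $\ell=\ell(u)$ and $h=d_\ell g$. Modulo $M_g$, we have $A\equiv B\equiv R$ and $S\equiv1$. Thus $A^3$ and $A^{-1}B$ lie in $\Gamma(M_g)$, and they fix $\ell$ by \eqref{eq:eigen}. It follows that $h$ conjugates both of them into $\Gamma$. We apply Lemma \ref{lem:transfer} with
\[
\alpha=hAh^{-1},\qquad\beta=hBh^{-1},\qquad x=he_1,\qquad v=hv_A.
\]
By \eqref{eq:twocones}, it shows that
\begin{equation}\label{eq:beforemove}
\sum_{j=0}^2\Bigl(\bigl\langle A^j(s\otimes v_A)\bigr\rangle_{g,\ell}-\bigl\langle A^jS^{-1}(s\otimes Sv_A)\bigr\rangle_{g,\ell}\Bigr)
\end{equation}
is an integer multiple of a toral class attached to $E_{a,b}$.

The matrices $\gamma_j\coloneqq A^jR^{-j}$ and $\gamma_j'\coloneqq A^jS^{-1}R^{-j}$ lie in $\Gamma(M_g)$. By \eqref{eq:eigen}, they satisfy
\[
\gamma_j^{-1}\ell=R^j\ell(u),\qquad(\gamma_j')^{-1}\ell=R^j\ell(u').
\]
Substitute $A^j=\gamma_jR^j$ and $A^jS^{-1}=\gamma_j'R^j$ in \eqref{eq:beforemove}. Using \eqref{eq:move} and $Rs=s$, we arrive at \eqref{eq:Zdef}.
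\end{proof}

\subsection{An example}

Let $m=0$, $q=5$, and $u=(1,2,3)$. Abbreviate $\langle s\rangle_{g,\ell}$ by the homogeneous coordinates of $\ell$. Then \eqref{eq:Zzero} reads
\[
Z_{g,u}=(3:1:1)+(1:3:1)+(1:1:3)-(2:1:1)-(1:2:1)-(1:1:2).
\]
Take $g=1$ and $N=53$, a level at which Ash, Grayson, and Green \cite{AGG} found cuspidal cohomology. By Proposition \ref{prop:sixterm}, this class comes from a closed flat attached to $E_{159,318}$. It also comes from a closed flat attached to $E_{a,b}$ for every other pair $2\leq a<b$ congruent to $(159,318)$ modulo $265$.

\section{Modular symbols vanishing on a congruence class}\label{sec:vanishing}

For $\GL_2$, it is known that modular symbols subject to congruence conditions still generate the homology, see Stevens \cite{Stevens}. We need a statement of this kind for $\GL_3$ in which each symbol is tested against only one coefficient vector.

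\begin{prop}\label{prop:vanishing}
Let $\Gamma'\subset\Gamma(q)$ have finite index, and let $\Theta$ be a modular symbol for $\Gamma'$. If
\[
\Theta\bigl(g(s\otimes v_R)\bigr)=0\qquad\text{for all }g\in\Gc,
\]
then $[\Theta]=0$ in $H^2(\Gamma',W)$.
\end{prop}

We first construct an auxiliary complex. Identifying a matrix with its columns, we write $\Gc=\Omega_1\times\Omega_2\times\Omega_3$ with $\Omega_i\coloneqq e_i+q\Z^3$. Each $\Omega_i$ is stable under $\Gamma'$. Let $\Fc$ be the space of all functions $F(x_1,x_2,x_3)$ from $\Gc$ to $k$, with the action $(\gamma F)(g)=F(\gamma^{-1}g)$.

For $I\subset\{1,2,3\}$, let $\Kc_I\subset\Fc$ consist of the functions which are polynomial of degree at most $3m$ in $x_i$ for each $i\notin I$. If $m=0$, this just means that they do not depend on these variables. Each $\Kc_I$ is stable under $\Gamma'$. We set
\[
\Pc\coloneqq\Kc_\emptyset,\qquad\Kc^p\coloneqq\bigoplus_{\#I=p+1}\Kc_I,\qquad(\delta F)_{\{i_0<\dots<i_p\}}\coloneqq\sum_{r=0}^p(-1)^rF_{\{i_0,\dots,i_p\}\setminus\{i_r\}}.
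\]

\begin{lemma}\label{lem:exact}
The space $\Pc$ consists of the polynomials in $g$ of degree at most $3m$ in each column, and the sequence
\begin{equation}\label{eq:Kseq}
0\to\Pc\to\Kc^0\to\Kc^1\to\delta\Kc^1\to0
\end{equation}
is exact.
\end{lemma}

\begin{proof}
Since $\Omega_i$ is Zariski dense, interpolation at a suitable finite subset of $\Omega_i$ defines a projection $\Pi_i$ of $\Fc$ onto the functions that are polynomial of degree at most $3m$ in $x_i$. If $m=0$, then $\Pi_i$ is evaluation at $x_i=e_i$, which makes sense over any field. The $\Pi_i$ commute, because they act on different variables. We have $\Pc=\Pi_1\Pi_2\Pi_3\Fc$, which gives the first claim.

For $J\subset\{1,2,3\}$, put
\[
\Fc_J\coloneqq\prod_{i\in J}(1-\Pi_i)\prod_{i\notin J}\Pi_i\,\Fc.
\]
Then $\Kc_I=\bigoplus_{J\subset I}\Fc_J$. As a complex of vector spaces, $\Pc\to\Kc^0\to\Kc^1\to\Kc^2$ therefore splits into summands indexed by $J$. The summand for $J$ has one copy of $\Fc_J$ for each $I\supset J$. If some $i$ is not in $J$, then matching $I$ with $I\cup\{i\}$ exhibits this summand as the cone of an isomorphism, so it is acyclic. The summand for $J=\{1,2,3\}$ lies entirely in $\Kc^2$. This proves exactness.
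\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
Define $j\colon W\to\Pc$ by
\[
j(w)(g)\coloneqq\det(g)^m\,w(gv_R).
\]
By our model of $V_m$, this is a polynomial of degree $3m$ in $g$. In case (b), $j$ is the identity map of $k$. In case (a), $j$ is $\SL_3(\C)$-equivariant, and it is injective because $V_m$ is absolutely irreducible and $v_R\neq0$. By complete reducibility, it has an equivariant left inverse. So in both cases it suffices to show that $[j\circ\Theta]=0$ in $H^2(\Gamma',\Pc)$.

Define $\ev\colon\Cc^p(\Pc)\to\Kc^p$ by
\[
(\ev F)_{\{i_0<\dots<i_p\}}(x_1,x_2,x_3)\coloneqq F(x_{i_0},\dots,x_{i_p})(x_1,x_2,x_3).
\]
A variable $x_i$ with $i\notin\{i_0,\dots,i_p\}$ enters only as an argument of a polynomial in $\Pc$, so $\ev F$ does lie in $\Kc^p$. The map $\ev$ is $\Gamma'$-equivariant, commutes with $\delta$, and extends the identity of $\Pc$. It is thus a morphism from the sequence \eqref{eq:resolution} with $L=\Pc$ to the sequence \eqref{eq:Kseq}.

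Connecting maps are natural. Hence $\pm[j\circ\Theta]$ is the image of $\ev(j\circ\Theta)\in H^0(\Gamma',\delta\Kc^1)$ under the connecting map of \eqref{eq:Kseq}. For $g=(x_1,x_2,x_3)\in\Gc$, we have $[x_1,x_2,x_3]=gs$, and so
\[
\ev(j\circ\Theta)(g)=\det(g)^m\,\Theta(gs\otimes gv_R)=0.
\]
Therefore $[j\circ\Theta]=0$.
\end{proof}

\begin{rmk}
If $m=0$, one can write down a primitive directly. Let
\[
\kappa(\gamma_0,\gamma_1)\coloneqq-\Theta[\gamma_0e_1,\gamma_0e_2,\gamma_1e_1],
\]
which is $\Gamma'$-invariant. By the hypothesis and \eqref{eq:fourterm} with $x_0=e_3$, it equals $\Theta[e_3,\gamma_0e_1,\gamma_1e_1]$. A second application of \eqref{eq:fourterm} shows that $\delta\kappa$ is the cocycle \eqref{eq:cocycle} of $\Theta$ with $x=e_1$.
\end{rmk}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:torsion}}\label{sec:proofs}

\subsection{Relations among the translates at \texorpdfstring{$q$}{q}}

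Let $\Gamma=\Gamma(N)$. It acts on $H^2(\Gamma(Nq),W)$ through $\SL_3(\F_q)$.

\begin{prop}\label{prop:invariant}
Let $u$ be admissible, and let $\Phi$ be a modular symbol for $\Gamma$ with $\Phi(Z_{g,u}(0,0))=0$ for all $g\in\Gc$. Then $d^*[\Phi]\in H^2(\Gamma(Nq),W)$ is invariant under $\Gamma$.
\end{prop}

\begin{proof}
For $\ell\in\PP$, put $\Phi_\ell\coloneqq\Phi\circ d_\ell$. This is a modular symbol for $\Gamma(Nq)$, and $\Phi_{\gamma\ell}=\Phi_\ell\circ\gamma^{-1}$ for $\gamma\in\Gamma$. By \eqref{eq:natural}, the linear map
\[
\rho\colon k[\PP]\to H^2(\Gamma(Nq),W),\qquad\ell\mapsto[\Phi_\ell],
\]
is $\SL_3(\F_q)$-equivariant.

Let $\Theta\coloneqq\sum_\sigma\operatorname{sgn}(\sigma)\Phi_{\ell(\sigma u)}$. By \eqref{eq:Zzero}, our hypothesis says that $\Theta(g(s\otimes v_R))=0$ for all $g\in\Gc$. Proposition \ref{prop:vanishing} gives $[\Theta]=0$. In other words, $\ker\rho$ contains
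\[
\sum_{\sigma\in\mathfrak{S}_3}\operatorname{sgn}(\sigma)\,\ell(\sigma u).
\]
This vector is non-zero, because the six lines are distinct. It lies in the submodule $k[\PP]_0$ of vectors with coefficient sum zero.

The module $k[\PP]$ is semisimple by Maschke's theorem, and its endomorphism algebra has dimension two by double transitivity. So $k[\PP]_0$ is irreducible, and it is contained in $\ker\rho$. Hence all the classes $[\Phi_\ell]$ coincide. Their common value is $\Gamma$-invariant, and taking $\ell=\F_qe_1$ shows that it equals $d^*[\Phi]$.
\end{proof}

\begin{lemma}\label{lem:ihara}
Let $(V,k)=(V_m,\C)$. If $d^*[\Phi]$ is invariant under $\Gamma$, then $[\Phi]=0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:cusp} (ii), the form $d^*\eta_\Phi$ is $\Gamma$-invariant. So the stabilizer $H$ of $\eta_\Phi$ in $\SL_3(\R)$ is a closed subgroup containing $\Gamma$ and $d\Gamma d^{-1}$. In particular, it contains
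\[
(1+Ne_{12})(1+Nq^{-1}e_{21}).
\]
This matrix has trace $3+N^2/q\notin\Z$, so none of its positive powers lies in $\Gamma$. A discrete group containing the lattice $\Gamma$ contains it with finite index. Hence $H$ is not discrete.

The Lie algebra of $H$ is thus non-zero and is normalized by the Zariski dense subgroup $\Gamma$. It follows that $H=\SL_3(\R)$. Then $\eta_\Phi$ equals its constant term along the upper triangular unipotent group, which vanishes by cuspidality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $\Mc(\Gamma(N))\to\Mc(\Gamma)$ sends toral classes to multiples of toral classes attached to the same field. It is surjective on cuspidal parts, because $H_2(\Gamma(N),V_m)\to H_2(\Gamma,V_m)$ is surjective. So we may assume that $\Gamma=\Gamma(N)$. There are only finitely many admissible triples, and every pair $(a,b)$ in the theorem belongs to one of them. It therefore suffices to find $M$ for the pairs that belong to a fixed $u$.

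Write $\Mc_{\cusp}\coloneqq H^3_{\cusp}(\Gamma,V_m)$, and let $g\in\Gc$. By Proposition \ref{prop:sixterm}, the polynomial $Z_{g,u}$ takes values in $\Mc_{\cusp}$ on a Zariski dense set of pairs $(a,b)$. Hence it does so everywhere, including at $(0,0)$.

Let $\Phi$ be a modular symbol that vanishes on all the classes $Z_{g,u}(0,0)$. Then $[\Phi]=0$ by Proposition \ref{prop:invariant} and Lemma \ref{lem:ihara}. So $\Phi$ vanishes on $\Mc_{\cusp}$ by Proposition \ref{prop:cusp} (i). We conclude that the classes $Z_{g,u}(0,0)$ span the finite-dimensional $\Q$-vector space $\Mc_{\cusp}$. Choose $g_1,\dots,g_n\in\Gc$ such that the $Z_{g_i,u}(0,0)$ form a basis.

Let $\Delta(a,b)\in\Q[a,b]$ be the determinant of $Z_{g_1,u}(a,b),\dots,Z_{g_n,u}(a,b)$ with respect to this basis. We have $\Delta(0,0)=1$. By $2$-adic continuity, there is an $r$ such that $\Delta(a,b)\neq0$ whenever $2^r$ divides both $a$ and $b$. Put
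\[
M\coloneqq2^rM_{g_1}\cdots M_{g_n},
\]
which is prime to $q$. Let $2\leq a<b$ be multiples of $M$ such that $(a,b)$ belongs to $u$. Then the classes $Z_{g_i,u}(a,b)$ form a basis of $\Mc_{\cusp}$, and they lie in $C_m(\Gamma,E_{a,b})$ by Proposition \ref{prop:sixterm}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:torsion}}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
We are in case (b), so each $Z_{g,u}$ is constant. By the Chinese remainder theorem, there is a pair $(a,b)$ as in Proposition \ref{prop:sixterm} for every $g$. Hence $\Phi(Z_{g,u}(0,0))=0$ for all $g\in\Gc$, and Proposition \ref{prop:invariant} applies.

The index $[\Gamma:\Gamma(Nq)]$ is invertible in $k$. So for every intermediate group $\Gamma'$, restriction identifies $H^2(\Gamma',k)$ with $H^2(\Gamma(Nq),k)^{\Gamma'}$. Consequently, $d^*[\Phi]\in H^2(\Gamma_0,k)$ is the restriction of a class $c\in H^2(\Gamma,k)$. Equivalently, $(d^{-1})^*c$ is the restriction of $[\Phi]$ to $\Gamma^0\coloneqq d\Gamma_0d^{-1}$.

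Both $\Gamma_0$ and $\Gamma^0$ have index $\nu\coloneqq q^2+q+1$ in $\Gamma$. By the definition of the Hecke operators,
\[
T_q[\Phi]=\operatorname{cor}_{\Gamma_0}^{\Gamma}\bigl(d^*[\Phi]\bigr)=\nu c,\qquad
T_q^*c=\operatorname{cor}_{\Gamma^0}^{\Gamma}\bigl((d^{-1})^*c\bigr)=\nu[\Phi].
\]
Together, these give the claim.
\end{proof}

\section{Proof of Corollaries \ref{cor:count} and \ref{cor:periods}}\label{sec:cors}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Let $H=X^{1/6}$. Theorem \ref{thm:main} applies to $\gg H^2$ pairs $(a,b)$ with $b+1\leq H$. For these, the roots of $f_{a,b}$ lie in $(0,H)$. So the discriminant of $E_{a,b}$ is at most $H^6=X$.

It remains to bound the number of pairs that give the same field $E$. The pair $(a,b)$ is determined by the minimal polynomial of the totally positive unit $\theta\in E$, whose conjugates lie between $H^{-2}$ and $H$. Under the logarithmic embedding, the totally positive units of $E$ form a lattice of rank two. Its non-zero vectors have length at least an absolute constant, because only finitely many algebraic integers of degree at most three have all their conjugates in a given bounded set. Hence $E$ contains $O((\log H)^2)$ such units, with an absolute implied constant. This leaves $\gg H^2(\log H)^{-2}$ distinct fields.
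\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:periods}]
Let $\mathfrak{p}$ be the tangent space of $\Xs$ at the base point. Since $\pi$ is cohomological, for some $m$ there is a non-zero harmonic cocycle $\omega\in\Hom_{\SO_3}(\wedge^2\mathfrak{p}\otimes(V_m\otimes\C),\pi)$, see \cite{BW,HR}. After translating by an element of $\GL_3$ over the finite adeles, we may assume that the automorphic forms in its image do not all vanish on $\SL_3(\R)$. Then
\[
\eta(g\xi)(gv)\coloneqq\omega(\xi\otimes v)(g),\qquad g\in\SL_3(\R),\quad\xi\in\wedge^2\mathfrak{p},
\]
defines a non-zero harmonic cuspidal $2$-form for some $\Gamma=\Gamma(N)$.

Let $E$ be one of the fields counted in Corollary \ref{cor:count}. By Proposition \ref{prop:cusp}, there are $\iota$ and $v$ such that $\eta(v)$ has non-zero integral over the corresponding flat torus. Let $\mathcal{T}\cong\R^2$ be the identity component of the norm one group of $\iota(E)\otimes\R$. Choose $h\in\SL_3(\R)$ such that $h^{-1}\mathcal{T}h$ is diagonal, and let $\xi_0\in\wedge^2\mathfrak{p}$ be the area element of the diagonal flat. Put
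\[
\varphi(g)\coloneqq\omega(\xi_0\otimes h^{-1}v)(gh).
\]
This is a smooth vector in $\pi$. Since $\mathcal{T}$ fixes $v$, the integral of $\eta(v)$ is a non-zero multiple of the mean value of the periodic function $\varphi|_{\mathcal{T}}$.

The function $\varphi\circ\iota$ on $\R_{>0}E^\times\backslash\A_E^\times$ is invariant under a compact open subgroup of the finite ideles. It thus descends to a compact abelian Lie group, whose identity component is the image of $\mathcal{T}$. We have just seen that its integral over this component is non-zero. Expanding the indicator function of the identity component in characters of the finite component group gives the required $\chi$.
\end{proof}

\section{Questions for future work}\label{sec:questions}

Several natural problems remain open.

\begin{enumerate}[leftmargin=*]
\item Is $C_m(\Gamma,E)=H^3_{\cusp}(\Gamma,V_m)$ for every totally real cubic field $E$, as Ash and Yasaki ask for $m=0$? Our argument varies $E$ in a polynomial family and does not reach a field fixed in advance. It would already be interesting to treat a positive proportion of fields.
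\item Theorem \ref{thm:main} says that closed flats span $H_2(\Gamma,\Q)$ modulo the classes coming from the boundary. Do they span all of $H_2(\Gamma,\Q)$?
\item Does Corollary \ref{cor:periods} hold for cusp forms that are not cohomological? If the central character is trivial, can one take $\chi=1$? The second question concerns sums of toral classes over a class group, which our method does not control.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ABC} N. C. Ankeny, R. Brauer, and S. Chowla, \emph{A note on the class-numbers of algebraic number fields}, Amer. J. Math. \textbf{78} (1956), 51--61.

\bibitem{AGG} A. Ash, D. Grayson, and P. Green, \emph{Computations of cuspidal cohomology of congruence subgroups of $\SL(3,\Z)$}, J. Number Theory \textbf{19} (1984), 412--436.

\bibitem{AR} A. Ash and L. Rudolph, \emph{The modular symbol and continued fractions in higher dimensions}, Invent. Math. \textbf{55} (1979), 241--250.

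\bibitem{AY1} A. Ash and D. Yasaki, \emph{Steinberg homology, modular forms, and real quadratic fields}, J. Number Theory \textbf{224} (2021), 323--367.

\bibitem{AY2} A. Ash and D. Yasaki, \emph{The cuspidal cohomology of $\GL_3/\Q$ and cubic fields}, preprint.

\bibitem{ANP} G. Avramidi and T. T. Nguyen-Phan, \emph{Flat cycles in the homology of $\Gamma\backslash\SL_m\R/\SO(m)$}, Comment. Math. Helv. \textbf{90} (2015), 645--666.

\bibitem{BLS} H. Bass, M. Lazard, and J.-P. Serre, \emph{Sous-groupes d'indice fini dans $\SL(n,\Z)$}, Bull. Amer. Math. Soc. \textbf{70} (1964), 385--392.

\bibitem{Borel} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in: Manifolds and Lie groups, Progr. Math. \textbf{14}, Birkh\"auser, 1981, 21--55.

\bibitem{BS} A. Borel and J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973), 436--491.

\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

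\bibitem{HR} G. Harder and A. Raghuram, \emph{Eisenstein cohomology for $\GL_N$ and the special values of Rankin--Selberg $L$-functions}, Ann. of Math. Stud. \textbf{203}, Princeton Univ. Press, 2020.

\bibitem{Ihara} Y. Ihara, \emph{On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975, 161--202.

\bibitem{Katok} S. Katok, \emph{Closed geodesics, periods and arithmetic of modular forms}, Invent. Math. \textbf{80} (1985), 469--480.

\bibitem{KZ} W. Kohnen and D. Zagier, \emph{Modular forms with rational periods}, in: Modular forms (Durham, 1983), Horwood, 1984, 197--249.

\bibitem{Manin} Yu. I. Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972), 19--66.

\bibitem{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 605--674.

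\bibitem{Stevens} G. Stevens, \emph{The cuspidal group and special values of $L$-functions}, Trans. Amer. Math. Soc. \textbf{291} (1985), 519--550.

\bibitem{TV} E. Thomas and A. T. Vasquez, \emph{On the resolution of cusp singularities and the Shintani decomposition in totally real cubic number fields}, Math. Ann. \textbf{247} (1980), 1--20.

\bibitem{Waldspurger} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985), 173--242.

\end{thebibliography}

\end{document}
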